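\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sca}{\mathfrak{a}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ee}{\mathrm{e}}

\title{Ground States of Two-Component Bose Gases with Interspecies Attraction: Stability and Quantum Droplets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the many-body ground states of a two-component Bose gas in $\R^2$. The intraspecies interactions are fixed repulsive potentials of finite range, hard discs included, and the interspecies interaction is a weak attraction. Gross-Pitaevskii theory predicts that such a mixture collapses beyond a threshold. We prove that it forms a self-bound liquid instead, as predicted by Petrov and Astrakharchik. The energy is extensive, and we determine the binding energy per particle, with its exact constant, in the limit of weak attraction. For finite droplets, with or without trapping potentials, we prove that the energy and the densities of both components are described by the functional $\int(|\nabla u|^2+Vu^2+\pi u^4\log u^2)$.
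\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the two-component Bose gas in $\R^2$ with Hamiltonian
\begin{equation}\label{H}
H=\sum_{i=1}^N\big(-\Delta_i+U_{\sigma_i}(x_i)\big)+\sum_{i<j}v_{\sigma_i,\sigma_j}(x_i-x_j).
\end{equation}
Here $\sigma_i=\pm1$ is the species of the $i$-th particle, and $U_\pm\ge0$ are trapping potentials, possibly zero. The interactions are measurable and radial, vanish outside the unit disc, and satisfy
\begin{equation}\label{cond:v}
\begin{gathered}
0\le v_{\sigma,\sigma}\le\infty,\qquad v_{\sigma,\sigma}\ge c>0\ \text{ near the origin},\\
v_{+,-}=v_{-,+}=-\eps W,\qquad 0\le W\in L^\infty(\R^2),\qquad \textstyle\int W=1 .
\end{gathered}
\end{equation}
The functions $v_{+,+}$, $v_{-,-}$ and $W$ are fixed, and $\eps>0$ is small. We denote by $E(N)$ the infimum of the quadratic form of $H$ over all populations $N_++N_-=N$ and all normalized wave functions that are symmetric in each species.

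The usual description of such a mixture is the Gross-Pitaevskii (GP) problem
\begin{equation}\label{GP}
\inf\Big\{\int_{\R^2}\Big[\sum_{i=1}^2\Big(|\nabla u_i|^2+V_iu_i^2-\frac{a_i}2u_i^4\Big)-\beta u_1^2u_2^2\Big]:\ \int_{\R^2}(u_1^2+u_2^2)=1\Big\}.
\end{equation}
Let $a^*=\|w\|_2^2$, where $w$ is the positive radial $H^1$ solution of $\Delta w-w+w^3=0$. For $a_1,a_2<a^*$, problem \eqref{GP} has minimizers below the threshold
\begin{equation}\label{betastar}
\beta^*=a^*+\sqrt{(a^*-a_1)(a^*-a_2)}
\end{equation}
and none above it, see Bao and Cai \cite{BC}. Guo, Li, Wei and Zeng \cite{GLWZ}, extending the one-component analysis of \cite{GS}, studied the threshold itself for $a_1,a_2>0$. They proved that, if the traps have a common minimum point, the two densities become proportional and concentrate at a point as $\beta\nearrow\beta^*$. Their decomposition of the energy gives the threshold \eqref{betastar} for repulsive components, $a_1,a_2<0$, as well.

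Our aim is to determine what the gas does when GP theory predicts collapse. Petrov \cite{P} argued that, if each component is repulsive, quantum fluctuations stop the collapse and a dilute liquid appears. Petrov and Astrakharchik \cite{PA} derived the equation of state of the planar liquid from Bogoliubov's approximation and tested it by Monte Carlo simulation. These \emph{quantum droplets} were later observed \cite{Cab,Sem}; see \cite{Zh} for the planar case. The logarithmic equation proposed in \cite{PA} was studied as a PDE in \cite{CS}.

To our knowledge, this prediction has not been derived from a many-body Hamiltonian before. Derivations of attractive GP functionals, such as \cite{LNR,Ng}, concern parameters for which minimizers exist. For a single species with point attraction, the binding energy grows exponentially in $N$ \cite{FS,LW}, so there is no liquid. The closest results on the energy concern nonnegative interactions: the leading order in the plane is due to Lieb and Yngvason \cite{LY}, the Bogoliubov correction to Fournais, Girardot, Junge, Morin and Olivieri \cite{FGJMO}, and mixtures are treated in \cite{MNO}. The closest result in spirit is the theorem of Lieb and Solovej \cite{LS,So} on the two-component charged Bose gas. There too the mean-field energy cancels and the Bogoliubov energy binds the system, but the energy is not extensive.

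\subsection{Main results}

Let $\sca_{\sigma,\tau}$ be the scattering length of $v_{\sigma,\tau}$, so that the regular radial solution of $-2\Delta f+v_{\sigma,\tau}f=0$ is a multiple of $\log(|x|/\sca_{\sigma,\tau})$ for $|x|>1$. We have $\log\sca_{+,-}=4\pi/\eps+O(1)$, see Appendix A.1. With Euler's constant $\gamma_E$, set
\begin{equation}\label{scales}
\sca=\sqrt{\sca_{+,+}\sca_{-,-}},\qquad L=\frac12\log\frac{\sca_{+,-}}{\sca},\qquad
\xi^2=\frac\pi2\,\ee^{2\gamma_E+1/2}\,\sca\,\sca_{+,-}.
\end{equation}
Thus $\eps\to0$ means $L\to\infty$. Our first result says that the free mixture is a liquid, and gives its binding energy.

\begin{thm}\label{thm1}
Suppose that \eqref{cond:v} holds and $U_\pm=0$. For small $\eps>0$ the limit of $E(N)/N$ as $N\to\infty$ exists, is finite, and equals $\inf_NE(N)/N$. Moreover,
\begin{equation}\label{binding}
\lim_{N\to\infty}\frac{E(N)}N=-\frac{4\ee^{-2\gamma_E-3/2}+o(1)}{\sca\,\sca_{+,-}\log(\sca_{+,-}/\sca)}\quad\text{as }\eps\to0 .
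\end{equation}
\end{thm}

This is the value predicted in \cite{PA}, in units where the kinetic energy is $-\Delta$. Note that $N\to\infty$ is taken first, and that no tuning of the potentials is required.

Surface and bulk energies are comparable when $N$ is of order $L^2$. The droplet then has size $\sqrt L\,\xi$, and we allow traps on this scale:
\begin{equation}\label{cond:V}
\begin{gathered}
U_\sigma(x)=\frac1{L\xi^2}V_\sigma\Big(\frac x{\sqrt L\,\xi}\Big),\quad\text{where either }V_\pm\equiv0,\\
\text{or }0\le V_\pm\in C(\R^2)\text{ and }\lim_{|y|\to\infty}V_\pm(y)=\infty .
\end{gathered}
\end{equation}
Define
\begin{equation}\label{funct}
\cE(u)=\int_{\R^2}\Big(|\nabla u|^2+\frac{V_++V_-}2u^2+\pi u^4\log u^2\Big),\qquad
e(m)=\inf_{u\in H^1,\ \int u^2=m}\cE(u).
\end{equation}
In contrast with \eqref{GP}, this problem has minimizers for every $m>0$, see Lemma \ref{lem:compact}. We write $\mathcal G_m$ for the set of nonnegative minimizers.

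\begin{thm}\label{thm2}
Suppose that \eqref{cond:v} and \eqref{cond:V} hold. If $\eps\to0$ and $N/L^2\to m\in(0,\infty)$, then
\begin{equation}\label{energy}
E(N)=\frac L{\xi^2}\big(e(m)+o(1)\big).
\end{equation}
\end{thm}

We next describe the shape of the droplet. Since its position need not be determined, we use the empirical measures
\[
\mu_\sigma=\frac1{L^2}\sum_{i:\,\sigma_i=\sigma}\delta_{x_i/(\sqrt L\,\xi)},
\]
and the distance $d(\mu,\mu')=\sup\{\int\phi\,d(\mu-\mu'):\ |\phi|\le1,\ |\nabla\phi|\le1\}$.

\begin{thm}\label{thm3}
Under the assumptions of Theorem \ref{thm2}, let $\Psi$ be a normalized state with $N_++N_-=N$ and $\langle\Psi,H\Psi\rangle\le E(N)+o(L\xi^{-2})$. Then
\begin{equation}\label{profile}
\inf_{u\in\mathcal G_m}\Big[d\big(\mu_+,\tfrac12u^2\big)+d\big(\mu_-,\tfrac12u^2\big)\Big]\to0
\end{equation}
in probability with respect to $|\Psi|^2$. In particular $N_\pm/N\to\frac12$.
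\end{thm}

\begin{rem}
The GP couplings at a length $s$ are $a_i=-4\pi N/\log(s/\sca_{\pm,\pm})$ and $\beta=4\pi N/\log(\sca_{+,-}/s)$. If $N/L^2\to m$ and $s$ is comparable to $\xi$, they are of order $L$, whereas
\[
\beta-\beta^*=8\pi m\log\frac s{\sqrt{\sca\,\sca_{+,-}}}-2a^*+o(1).
\]
Theorems \ref{thm2} and \ref{thm3} therefore describe the critical window around \eqref{betastar}. A denser gas probes a shorter length $s$ and returns to the stable side. This is the origin of the logarithm in \eqref{funct}.
\end{rem}

There are two difficulties in the proof. First, the attraction and the repulsion are each $L$ times larger than the energy we want, so we need Bogoliubov accuracy for an interaction without a sign. Second, nothing bounds the density in advance, and collapse has to be excluded on about $L$ dyadic scales.

We write $H$ as a sum of one-particle operators, each with the other particles frozen, as in \cite{Dy,LL,LY}. The main step is to bound each of them from below by an explicit function, chosen so that the sum of these functions is pointwise at least the Bogoliubov energy. This needs no second quantization and no prior proof of condensation. It also tolerates a drift in the kinetic energy, and this is how we retain the gradient term in \eqref{funct}. We borrow the averaging over translated grids from \cite{CLY}, the subdivision of crowded squares from \cite{DL,LuS}, and the use of Neumann boxes at Bogoliubov order from \cite{HHNST}. The trial state combines the constructions of \cite{So} and \cite{FGJMO}.

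Section 2 proves a lower bound in squares that holds for any number of particles. It relies on a Bogoliubov estimate, which is established in Section 3. In Section 4 we construct the trial state and prove Theorems \ref{thm1}--\ref{thm3}. Appendix A.1 contains the scattering facts and an integral, Appendix A.2 treats problem \eqref{funct}, and Appendix A.3 proves Lemma \ref{lem:small}.

\section{Stability of the Mixture}

From now on lengths are measured in units of $\xi$ and energies in units of $\xi^{-2}$. The interactions then have range $R=\ee^{-L+O(1)}$, and
\begin{equation}\label{v:scaled}
v_{\sigma,\sigma}\ge cR^{-2}\text{ on }B_{cR},\qquad |v_{+,-}|\le\frac C{LR^2},\qquad\int|v_{+,-}|=\frac{2\pi+o(1)}L .
\end{equation}
By \eqref{scales} we have $\log\sca_{\sigma,\tau}=-\sigma\tau L+c_0+c_1(\sigma+\tau)$, where $c_1$ does not depend on $L$ and $2c_0=\log\frac2\pi-2\gamma_E-\frac12$. Put
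\[
g=\frac{2\pi}L,\qquad r=L^{-50},\qquad\lambda=\log\frac1r,\qquad g_{\sigma,\tau}(s)=\frac{2\pi}{\log(s/\sca_{\sigma,\tau})}\quad(R<s\le1).
\]
The functions $g_{\sigma,\tau}$ are decreasing, and for fixed $\ell>0$,
\begin{equation}\label{running}
g_{\sigma,\tau}(r\ell)=\sigma\tau g+\frac{g^2}{2\pi}\big(c_0+c_1(\sigma+\tau)+\lambda-\log\ell\big)+O(\lambda^2L^{-3}).
\end{equation}
In lower bounds we may replace $\Psi$ by $|\Psi|$. All functions are therefore real, and no symmetry is imposed.

Fix $M,\Lambda\ge1$ and a power of two $K\ge1$. For $z\in[0,K]^2$, a \emph{square} means a cell of a grid $z+\ell\mathbb Z^2$, where $\ell\le K$ is a power of two. It is \emph{admissible} if $\ell\ge\ell_*$, where $\ell_*$ is the power of two in $[2R/r,4R/r)$. There are at most $2L$ admissible sizes. Let $\Omega_z$ be the set of points at distance at least $L^{-4}\ell$ from the boundaries of all squares of side $\ell$, for every admissible $\ell$. For uniformly distributed $z$, a given point lies outside $\Omega_z$ with probability at most $8L^{-3}$. Set
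\[
v^z_{\sigma,\sigma}(x,y)=v_{\sigma,\sigma}(x-y),\qquad
v^z_{\sigma,-\sigma}(x,y)=(1+L^{-2})\,v_{+,-}(x-y)1_{\Omega_z}(x)1_{\Omega_z}(y),
\]
and let $H^z$ be the Hamiltonian with these interactions. For large $L$ we get
\begin{equation}\label{shift}
H\ge\E_zH^z .
\end{equation}

Let $Y$ be a measurable vector field with $|Y|\le\Lambda L^{-1/2}$. For $n$ labelled particles in an admissible square $Q$, define the form
\begin{equation}\label{HQ}
H_Q[\Psi]=\int_{Q^n}\Big(\sum_i|\nabla_i\Psi-Y(x_i)\Psi|^2+\sum_{i<j}v^z_{\sigma_i,\sigma_j}(x_i,x_j)\Psi^2\Big),\qquad\Psi\in H^1(Q^n),
\end{equation}
and write
\[
\nu=\frac nL,\qquad S=\sum_i\sigma_i .
\]
Particles in disjoint admissible squares do not attract each other. Hence Neumann bracketing applies: if $Q$ is divided into admissible squares $Q'$, then $H_Q\ge\sum H_{Q'}$ for each distribution of the particles among them. Finally, let
\[
F(\rho)=\pi\rho^2\log\rho,\qquad F_M(\rho)=\min\{F(\rho),M\rho\}.
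\]
The function $F_M$ is Lipschitz, and $F_M(\rho)\ge-\pi\rho/\ee$. The goal of this section is the following bound.

\begin{prop}\label{prop:box}
There is $C_M$, independent of $K$ and $\Lambda$, such that for $L\ge L_0(M,K,\Lambda)$, every square $Q$ of side $K$, every $Y$ as above and every $n\ge0$,
\begin{equation}\label{box}
H_Q\ge K^2F_M\Big(\frac\nu{K^2}\Big)+\frac ML\big(|S|-L^{3/4}\big)_+-\frac{C_M}K\,\nu .
\end{equation}
\end{prop}

To study a square of side $\ell$ we rescale it to the unit square. Then $H_Q$ becomes $|Q|H_Q$, the range becomes $R'=R/\ell\le r/2$, and $|Y|\le K\Lambda L^{-1/2}\le1$. Write $X=(x_1,\dots,x_n)$, and let $X_i$ be $X$ with $x_i$ removed. Then
\begin{equation}\label{split}
\begin{gathered}
|Q|H_Q[\Psi]=\sum_i\int q_i[\Psi(\cdot,X_i)]\,dX_i,\\
q_i[\psi]=\int\Big(|\nabla\psi-Y\psi|^2+\frac12\sum_{j\ne i}v^z_{\sigma_i,\sigma_j}(x,x_j)\psi^2\Big)dx .
\end{gathered}
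\end{equation}

We first control the attraction by the kinetic energy alone. Let $k_1=\lceil\log_2(1/R')\rceil\le2L$. For a configuration, let $m_k\ge1$ be the largest number of its points in a disc of radius $2^{-k}$, with $m_k=1$ for the empty configuration. Let $k_0$ be the least integer in $[0,k_1]$, if there is one, such that
\begin{equation}\label{k0}
\sum_{k=k_0}^{k_1}(m_k-1)\le\delta_0L .
\end{equation}
Concentration is measured, before rescaling, by
\[
\cC_Q(X)=\max_D\frac1{|D|}\min\Big\{\frac{(n_D-2)_+}L,\ \nu_0\Big\}^3,
\]
where $D\subset Q$ runs over the squares of side at least $R$, and $n_D$ counts the particles in $D$. The constants $\delta_0,\nu_0\in(0,1)$ are fixed in the next lemma.

\begin{lem}\label{lem:attr}
There are $\delta_0,\nu_0,c,C>0$, depending only on $W$, such that for large $L$ and all admissible $Q$ we have:
\begin{enumerate}
\item If $k_0=k_0(X_i)$ exists and $P_k(x)=4^kL^{-2}\big(\#\{j\ne i:|x-x_j|\le2^{1-k}\}\big)^2$, then
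\begin{equation}\label{onebody}
q_i[\psi]\ge\frac15\|\nabla\psi\|_2^2+\delta_0\sum_{k=k_0}^{k_1}\int P_k\psi^2-C4^{k_0}\|\psi\|_2^2 .
\end{equation}
\item If $\nu\le\nu_0$, then $|Q|H_Q\ge cL|Q|\cC_Q-CL$.
\end{enumerate}
\end{lem}

\noindent{\bf Proof.}
(1) Let $\kappa=2^{k_0}$, and let $G$ be the Neumann Green function of $-\Delta+\kappa^2$ on the unit square. For $P\ge0$, the Schur test gives
\begin{equation}\label{schur}
\int P\psi^2\le\|GP\|_\infty\big(\|\nabla\psi\|_2^2+\kappa^2\|\psi\|_2^2\big).
\end{equation}
By the method of images, for $s\le2/\kappa$,
\begin{equation}\label{green}
s^{-2}\int_{B_s(y)}G(x,y')\,dy'\le C\log\Big(2+\frac1{\kappa(|x-y|+s)}\Big)\ee^{-c\kappa|x-y|}.
\end{equation}
Let $A_j$ be the negative part of $\frac12v^z_{\sigma_i,\sigma_j}(\cdot,x_j)$. It has integral at most $(\pi+o(1))/L$ and is supported at distance at least $L^{-4}$ from the boundary. Its mirror images thus contribute $O(L^{-1}\log L)$ to $GA_j$, and
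\[
GA_j\le\frac{\pi+o(1)}L\Big(\frac1{2\pi}\log\frac1{R'}+C\log L\Big)\le\frac12+o(1).
\]
We use this for the point $x_j$ nearest to $x$, and \eqref{green} for the others. At most $m_k-1$ of the others lie in $B_{2^{-k}}(x)$. Therefore
\[
\sum_jGA_j(x)\le\frac12+o(1)+\frac CL\Big(m_{k_0}+\sum_{k=k_0}^{k_1}(m_k-1)\Big)\le\frac12+o(1)+C\delta_0 .
\]
Next, $P_k\le Cm_kL^{-2}\sum_j4^k1_{B_{2^{1-k}}(x_j)}$. Hence \eqref{green} gives
\[
\sum_{k=k_0}^{k_1}GP_k\le C\Big(\frac1L\sum_{k=k_0}^{k_1}m_k\Big)^2\le C .
\]
For small $\delta_0$, the potential $P=\sum A_j+\delta_0\sum P_k$ thus satisfies $\|GP\|_\infty\le\frac7{10}$. Since $|\nabla\psi-Y\psi|^2\ge\frac9{10}|\nabla\psi|^2-9\psi^2$, we obtain \eqref{onebody}.

(2) Take $\nu_0\le\delta_0$. Then $k_0(X)$ exists and $k_0(X_i)\le k_0(X)$. Since $P_k\le4^k$, the sum in \eqref{onebody} may be extended to $0\le k\le k_1$. Now let $m_k$ and $k_0$ refer to $X$, and set
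\[
\cC'=\max_{0\le k\le k_1}4^k\Big(\frac{m_k-1}L\Big)^3\ge|Q|\cC_Q .
\]
The particles in a fullest disc show that $\sum_i\sum_kP_k(x_i)\ge L\cC'$. If $k_0\ge1$, its minimality gives
\[
\delta_0<\sum_{k\ge k_0-1}(4^{-k}\cC')^{1/3}\le C(4^{-k_0}\cC')^{1/3}.
\]
Thus $4^{k_0}\le1+C\cC'$ in all cases. Summing \eqref{onebody} yields $|Q|H_Q\ge(\delta_0L-Cn)\cC'-Cn$, which proves (2) for small $\nu_0$.
\qed

\vskip 0.1truein
In the smallest squares the repulsion dominates. The next lemma is proved in Appendix A.3.

\begin{lem}\label{lem:small}
If $Q$ has side $\ell_*$, $\nu>\nu_0$ and $L$ is large, then $H_Q\ge\nu/|Q|+\cC_Q$.
\end{lem}

The sharp constant comes from the following estimate, whose proof is given in Section 3.

\begin{lem}\label{lem:bog}
There is an absolute constant $C_0$ with the following property. Fix $A,\ell'>0$, and let $L$ be large depending on $A,\ell',K,\Lambda$. Let $Q$ be admissible of side $\ell\le\ell'$, and let $\nu\le A$. Suppose that
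\begin{equation}\label{hyp}
|Q|H_Q\ge L^{1/30}\quad\text{on functions supported in }\{|Q|\cC_Q\ge L^{1/25}\}.
\end{equation}
Then
\begin{equation}\label{bog}
|Q|H_Q\ge\pi\nu^2\log\frac\nu{\ell'^2}-C_0\nu(1+\sqrt\nu)+\min\Big\{\frac{S^2}L,\log L\Big\}.
\end{equation}
\end{lem}

\subsection{Proof of Proposition \ref{prop:box}}

\noindent{\bf Step 1.} We claim that there are $\theta\in(0,1)$ and a power of two $\ell_0\le1$ such that, for large $L$ and all $n$,
\begin{equation}\label{super}
H_Q\ge\frac1{|Q|}\Big(\nu-\frac{\nu_0}{10}\Big)+\theta\,\cC_Q\qquad\text{if }\ell_*\le\ell\le\ell_0 .
\end{equation}

Suppose first that $\nu\le\nu_0$. Then \eqref{hyp} holds by Lemma \ref{lem:attr}(2). Lemma \ref{lem:bog} with $\ell'=\ell_0$ gives
\[
|Q|H_Q\ge2\pi\nu^2\log\frac1{\ell_0}-C\nu\ge2\nu-\frac{\nu_0}{20},
\]
provided $\ell_0$ is small. Take the convex combination of this bound and Lemma \ref{lem:attr}(2), giving the latter the weight $\theta'/L$ with a small constant $\theta'$. This yields \eqref{super}.

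For $\nu>\nu_0$ we use induction on $\ell$. The case $\ell=\ell_*$ is Lemma \ref{lem:small}. Otherwise we divide $Q$ into four squares $Q'$. Since $\cC_Q\le\nu_0^3/|Q|+\sum\cC_{Q'}$, we have
\[
H_Q\ge\frac1{|Q|}\Big(4\nu-\frac{16\nu_0}{10}-\theta\nu_0^3\Big)+\theta\,\cC_Q\ge\frac\nu{|Q|}+\theta\,\cC_Q .
\]
The claim is proved.

\vskip 0.1truein
\noindent{\bf Step 2.} Let $Q$ have side $K$. Choose a power of two $\ell_1\le\ell_0$ with $\ell_1^{-2}\ge4M$, and put $A=K^2/\ell_1^2$. Dividing $Q$ into $A$ squares of side $\ell_1$, we get from \eqref{super} that
\begin{equation}\label{super2}
H_Q\ge\ell_1^{-2}\Big(\nu-\frac A{10}\Big)+\theta\big(\cC_Q-\ell_1^{-2}\big)_+ .
\end{equation}
If $\nu>A$, this gives $H_Q\ge2M\nu$, which implies \eqref{box}.

If $\nu\le A$, then \eqref{super2} verifies \eqref{hyp}, and we apply Lemma \ref{lem:bog} with $\ell'=K$. With $\rho=\nu/K^2$ it gives
\[
H_Q\ge K^2\Big[F(\rho)-\frac{C_0}K\rho(1+\sqrt\rho)\Big]+\frac1{K^2}\min\Big\{\frac{S^2}L,\log L\Big\}.
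\]
The bracket exceeds $M\rho$ once $\rho$ is larger than a constant depending on $M$. It is therefore at least $F_M(\rho)-C_M\rho/K$ for all $\rho$. When $|S|>L^{3/4}$, the last term equals $K^{-2}\log L\ge MA\ge M|S|/L$. This proves \eqref{box}.
\qed

\section{The Bogoliubov Energy in a Square}

This section is devoted to Lemma \ref{lem:bog}. We work in the unit square with $1\le n\le AL$. Constants may depend on $A,\ell',K,\Lambda$, unless stated otherwise.

Let $\omega_x$ be the uniform probability measure on the circle $\partial B_r(x)$, folded into the square by reflections. The logarithmic bound on the Green function gives
\begin{equation}\label{trace}
\langle\omega_x,\varphi\rangle^2\le C\lambda\|\varphi\|_{H^1}^2 .
\end{equation}
We write $\omega_j=\omega_{x_j}$ and $\varphi_j=\langle\omega_j,\varphi\rangle$.

Let $h$ be the power of two in $[L^{-1/10},2L^{-1/10})$. Let $\chi_c$ be the piecewise bilinear hat functions at the nodes $c$ of the grid of mesh $h$. Then $\sum\chi_c=1$, and $w_c=\int\chi_c$ is comparable to $h^2$. Define
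\[
n_c=\sum_j\chi_c(x_j),\qquad S_c=\sum_j\sigma_j\chi_c(x_j),\qquad
\cM=\frac1{L^2}\sum_cn_c^2,\qquad\cS=\frac1{L^2}\sum_c\frac{S_c^2}{w_c}.
\]

We call $X_i$ \emph{regular} if the discs $B_r(x_j)$, $j\ne i$, are disjoint and contained in the square. For such $X_i$ we shall replace $q_i$ by
\begin{equation}\label{qtilde}
\tilde q_i[\varphi]=\|\nabla\varphi-Y\varphi\|_2^2-\frac CL\|\nabla\varphi\|_2^2+\sum_{j\ne i}(g\sigma_i\sigma_j+g'_{ij})\varphi_j^2,
\end{equation}
where, with a sufficiently large $C$,
\begin{equation}\label{gprime}
g'_{ij}=\frac{g^2}{2\pi}\big(c_0+c_1(\sigma_i+\sigma_j)+\lambda-\log\ell'\big)-C\lambda^2L^{-3}.
\end{equation}

\begin{lem}\label{lem:dyson}
Let $\Psi$ be supported in $\{\cM\le2L^{-1/20}\}$. Let $\Theta_i(x;X_i)$ be measurable functions with $|\Theta_i|\le L$. Suppose that $\tilde q_i[\varphi]\ge\int\Theta_i\varphi^2$ for all $\varphi\in H^1$, whenever $X_i$ is regular and $\Psi(\cdot,X_i)\not\equiv0$. Then
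\[
|Q|H_Q[\Psi]\ge\int\Big(\sum_i\Theta_i(x_i;X_i)-L^{-5}\Big)\Psi^2 .
\]
\end{lem}

\noindent{\bf Proof.}
Let $\psi=\Psi(\cdot,X_i)\not\equiv0$, and suppose first that $X_i$ is regular. Let $\varphi$ be the function that equals $\psi$ outside the discs $B_r(x_j)$ and is harmonic in each of them. Then $\|\varphi\|_{H^1}\le C\|\psi\|_{H^1}$.

We set aside $L^{-2}\|\nabla\psi\|_2^2$ and drop the factors $1_{\Omega_z}$. Up to an overall factor $1-L^{-2}$, we may then keep the repulsive potentials as they are and multiply $v_{+,-}$ by $(1+L^{-2})/(1-L^{-2})$. By Appendix A.1, this changes $g_{+,-}$ by $O(L^{-3})$.

In $B_r(x_j)$ write $\psi=\psi^0+\psi^\perp$, where $\psi^0$ is the angular mean. The two parts decouple. By \eqref{dyson}, the radial part has energy at least $g_{\sigma_i,\sigma_j}(r\ell)\varphi_j^2\ge g_{\sigma_i,\sigma_j}(r\ell')\varphi_j^2$. For $\psi^\perp$ we drop a repulsive potential. An attractive one is at most $CL^{-1}|x-x_j|^{-2}$ in size by \eqref{v:scaled}, and $\int|x-x_j|^{-2}|\psi^\perp|^2\le\int|\nabla\psi^\perp|^2$. By Dirichlet's principle, the energy of $\psi^\perp$ is therefore at least $(1-C/L)\int_{B_r(x_j)}|\nabla\varphi|^2$.

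The discs have total area at most $CL^{-99}$. By the embedding $H^1\subset L^4$, exchanging $\psi$ and $\varphi$ in the terms that contain $Y$ or $\Theta_i$ costs at most $L^{-20}\|\psi\|^2_{H^1}$. Using \eqref{running}, we arrive at
\begin{equation}\label{reg}
q_i[\psi]\ge\int\Theta_i\psi^2+\frac1{2L^2}\|\nabla\psi\|_2^2-L^{-10}\|\psi\|_2^2 .
\end{equation}

Now let $X_i$ be irregular, and let $d_*$ be the least distance between two of its points. The bound on $\cM$ gives $m_k\le CL^{39/40}$ for $2^{-k}\le h$, and $m_k=1$ for $2^{-k}<d_*/2$. The sum in \eqref{k0} may thus include $L^{1/50}+1$ nonzero terms with $2^{-k}\le h$. Hence $k_0(X_i)$ exists, and
\[
4^{k_0}\le h^{-2}+C4^{-L^{1/50}}(d_*+R')^{-2}.
\]
By \eqref{onebody}, the bound \eqref{reg} remains true with the additional error $C(L+4^{k_0})\|\psi\|_2^2$.

A set of area $Cr$ carries at most $Cr^{1/2}\|\phi\|_{H^1}^2$ of the mass $\int\phi^2$. Also, \eqref{schur} with $\kappa=1$ gives $\int(|x-y|+R')^{-2}\phi(x)^2dx\le CL^2\|\phi\|_{H^1}^2$. Applying these facts in one variable at a time, we obtain
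\[
\int_{X_i\text{ irregular}}\Psi^2\le Cn^2r^{1/2}\|\Psi\|_{H^1}^2,\qquad
\int\frac{\Psi^2}{(d_*+R')^2}\le Cn^2L^2\|\Psi\|_{H^1}^2 .
\]
The additional errors therefore sum to at most $L^{-10}\|\Psi\|^2_{H^1}$. The kinetic term in \eqref{reg} absorbs the gradient part of this, and the lemma follows from \eqref{split}.
\qed

\vskip 0.1truein
We next compare the signed point interactions with their local average
\[
\bar s_i(x)=\frac1L\sum_{j\ne i}\sum_c\sigma_j\chi_c(x_j)\frac{\chi_c(x)}{w_c}.
\]

\begin{lem}\label{lem:avg}
If $\cM(X)\le2L^{-1/20}$, then for all $\varphi\in H^1$,
\begin{equation}\label{avg}
\Big|\frac1L\sum_{j\ne i}\sigma_j\varphi_j^2-\int\bar s_i\varphi^2\Big|\le C\lambda L^{-1/80}\|\varphi\|_{H^1}^2 .
\end{equation}
\end{lem}

\noindent{\bf Proof.}
By the Cauchy-Schwarz inequality, the left side is at most $(B_-B_+)^{1/2}$, where
\[
B_\pm=\frac1L\sum_{j,c}\frac{\chi_c(x_j)}{w_c}\int\chi_c\,(\varphi_j\pm\varphi)^2 .
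\]
Let $c^*$ be the part of the unit square covered by the square of side $4h$ centered at $c$. If $\chi_c(x_j)>0$, the rescaled form of \eqref{trace} and the Poincar\'e inequality give
\[
\frac1{w_c}\int\chi_c(\varphi_j-\varphi)^2\le C\lambda\int_{c^*}|\nabla\varphi|^2 .
\]
Since $n_c\le2L^{39/40}$, we get $B_-\le C\lambda L^{-1/40}\|\nabla\varphi\|_2^2$. This and \eqref{trace} give $B_+\le C\lambda\|\varphi\|^2_{H^1}$.
\qed

\subsection{Proof of Lemma \ref{lem:bog}}

\noindent{\bf Step 1.} \emph{Reduction to nearly neutral configurations.}
We have $|\nabla_i\cM|\le C/(Lh)$ and $|\nabla_i\cS|\le C/(Lh^3)$. Use a quadratic partition of unity in the variables $L^{1/20}\cM$ and $L^{1/100}\cS$. The IMS localization formula is not affected by $Y$, and its error is at most $nL^{-4/3}=o(1)\nu$. It thus suffices to treat functions supported in one of the sets
\begin{align*}
\mathrm{I}&=\{\cM\ge L^{-1/20}\},\\
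\mathrm{II}&=\{\cM\le2L^{-1/20},\ \cS\ge L^{-1/100}\},\\
\mathrm{III}&=\{\cM\le2L^{-1/20},\ \cS\le2L^{-1/100}\}.
\end{align*}
Note that the right side of \eqref{bog} is at most $C+\log L$.

On I some $n_c$ is at least $L^{19/20}/A$. Hence $|Q|\cC_Q\ge cL^{-3/20}h^{-2}\ge L^{1/25}$, and \eqref{bog} follows from \eqref{hyp}.

On II, the estimates \eqref{trace} and \eqref{avg} show that Lemma \ref{lem:dyson} applies with
\[
\Theta_i=2\pi\sigma_i\bar s_i-C\lambda L^{-1/80}.
\]
Since $\sum_i\sigma_i\bar s_i(x_i)\ge L\cS-Ch^{-2}$, we obtain $\sum_i\Theta_i(x_i)\ge L^{99/100}$. So \eqref{bog} holds again, and it remains to consider III.

\vskip 0.1truein
\noindent{\bf Step 2.} \emph{A one-particle bound on} III.
Put $\delta=L^{-1/300}$ and $b=gn/(1-\delta)^2$, and let
\begin{equation}\label{tb}
t_b(p)=1+\frac{p^2-\sqrt{p^4+4bp^2}}{2b},\qquad\text{so that}\qquad b(1-t_b)^2=p^2\,t_b .
\end{equation}
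This function decreases in $|p|$, with $t_b(0)=1$ and $0<t_b\le\min\{1,b/p^2\}$. In terms of the Neumann Laplacian, define
\[
\cT=t_b(\sqrt{-\Delta}),\qquad\cZ=\nabla(-\Delta)^{-1}(1-\cT).
\]
Let $\cT'$ be $\cT$ minus the projection onto constants. Then \eqref{tb} reads
\begin{equation}\label{riccati}
b\,\cZ^*\cZ=\cT'.
\end{equation}
Set
\begin{gather*}
s_i=\sum_{j\ne i}\sigma_j\omega_j,\qquad Z_i=g\sigma_i\cZ s_i,\qquad\mathsf t(x)=\langle\omega_x,\cT\omega_x\rangle,\\
\eta_i=\sum_{j\ne i}g'_{ij}-g\int\mathsf t .
\end{gather*}
We claim that Lemma \ref{lem:dyson} applies with
\begin{equation}\label{Theta}
\Theta_i(x)=g\sigma_i\langle\omega_x,\cT s_i\rangle+g\,\mathsf t(x)+\eta_i-\frac{\|Z_i\|_2^2}{1-\delta}+2\int Z_i\cdot Y-\frac\delta L .
\end{equation}

By \eqref{trace} we have $\mathsf t\le C\lambda$ and $|\Theta_i|\le C\lambda$ for all configurations. On III we also have $\|\bar s_i\|_2\le CL^{-1/200}$. Lemma \ref{lem:avg} then gives the first of the bounds
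\begin{equation}\label{neutral}
\Big|g\sum_{j\ne i}\sigma_j\varphi_j^2\Big|\le CL^{-1/200}\|\varphi\|_{H^1}^2,\qquad
|g\langle s_i,\varphi\rangle|\le CL^{-1/200}\|\varphi\|_{H^1},
\end{equation}
and the second follows by polarizing with the constant function.

Write $\varphi=\bar\varphi+\zeta$ with $\int\zeta=0$, and put $\Xi=\nabla\zeta-\bar\varphi Y$. Then
\[
\|\zeta\|_{H^1}^2\le C\big(\|\Xi\|_2^2+\bar\varphi^2/L\big).
\]
Let $\approx$ denote equality up to $CL^{-1/200}(\|\Xi\|_2^2+\bar\varphi^2/L)$. The first two terms of \eqref{qtilde} are then $\approx\|\Xi\|_2^2$.

Let $U=g\sigma_i\cT s_i$. As $\cT$ is bounded from $L^2$ to $H^1$, \eqref{neutral} gives $\int U\zeta^2\approx0$ and $g\sum\sigma_j\zeta_j^2\approx0$. In the next formula the terms with $\bar\varphi^2$ cancel, because $\cT1=1$:
\begin{align*}
g\sigma_i\sum_{j\ne i}\sigma_j\varphi_j^2-\int U\varphi^2
&\approx2\bar\varphi\,g\sigma_i\langle(1-\cT)s_i,\zeta\rangle=2\bar\varphi\int Z_i\cdot\nabla\zeta\\
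&\approx2\bar\varphi\int Z_i\cdot\Xi+2\|\varphi\|_2^2\int Z_i\cdot Y .
\end{align*}
Here we used $\|Z_i\|_2\le C$, which follows from \eqref{neutral}. Likewise $\|U\|_{H^1}\le C$. Thus $U$ and its circular mean $x\mapsto\langle\omega_x,U\rangle$ differ by at most $Cr$ in $L^2$, and may be exchanged.

Finally, the quadratic form $\sum_{j\ne i}g'_{ij}\varphi_j^2-\int(g\mathsf t+\eta_i)\varphi^2$ vanishes on constants and is bounded by $C\lambda^2L^{-1}\|\varphi\|_{H^1}^2$. Its size is therefore at most $C\lambda^2L^{-1}(|\bar\varphi|\|\zeta\|_{H^1}+\|\zeta\|^2_{H^1})\approx0$.

Adding these relations, we find for large $L$ that
\[
\tilde q_i[\varphi]-\int\Theta_i\varphi^2\ge(1-\delta)\|\Xi\|_2^2+2\bar\varphi\int Z_i\cdot\Xi+\frac{\bar\varphi^2\|Z_i\|_2^2}{1-\delta}\ge0 .
\]
This proves the claim.

\vskip 0.1truein
\noindent{\bf Step 3.} \emph{Summation over the particles.}
Let $s=\sum_j\sigma_j\omega_j$ and $P=\langle s,\cT's\rangle\ge0$. At $x=x_i$, the first two terms of \eqref{Theta} add up to $g\sigma_i\langle\omega_i,\cT s\rangle$. Their sum over $i$ is $gS^2+gP$. By \eqref{riccati} and \eqref{trace},
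\[
\sum_i\frac{\|Z_i\|_2^2}{1-\delta}=\frac{g^2}{(1-\delta)b}\Big((n-2)P+\sum_i\langle\omega_i,\cT'\omega_i\rangle\Big)\le(1-\delta)gP+Cng^2\lambda .
\]

For the drift term, we use $\sum_iZ_i=gS\cZ s-g\sum_i\cZ\omega_i$ and $\|\cZ\omega_i\|_2\le C\sqrt\lambda$. The second part contributes $o(1)\nu$. If $n\le L^{1/4}$, so does the first. If $n>L^{1/4}$, we use $\|g\cZ s\|_2^2\le gP/n$ to get
\[
2\Big|gS\int\cZ s\cdot Y\Big|\le\delta gP+\frac{CS^2}{\delta nL}\le\delta gP+\frac g4S^2 .
\]
In both cases the terms with $P$ add up to a nonnegative quantity. The part of $\sum_{i\ne j}g'_{ij}$ that contains $c_1$ is bounded by $Cg^2n|S|\le\frac g4S^2+o(1)\nu$. Hence
\begin{equation}\label{sum}
\sum_i\Theta_i(x_i)\ge\frac g2S^2+\frac{(gn)^2}{2\pi}(c_0+\lambda-\log\ell')-gn\int\mathsf t-o(1)\nu .
\end{equation}

The circular mean multiplies the Neumann eigenfunction of momentum $p\in\pi\mathbb N_0^2$ by the Bessel function $J_0(r|p|)$. Therefore
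\[
\int\mathsf t=\sum_{p\in\pi\mathbb N_0^2}t_b(p)J_0(r|p|)^2\le\int_{\R^2}t_b(p)J_0(r|p|)^2\frac{dp}{4\pi^2}+C'(1+\sqrt b),
\]
with an absolute constant $C'$. Indeed, the points on the axes contribute at most $1+C'\sqrt b$. For any other $p$ we compare with the cell $p-[0,\pi]^2$, on which $t_b\ge t_b(p)$. Since $|(J_0^2)'(x)|\le C/(1+x)$, the variation of $J_0^2$ over these cells costs only $O(r\lambda)$.

We insert Lemma \ref{lem:int} into \eqref{sum}. Since $b=2\pi\nu(1+O(\delta))$ and $\delta\lambda\to0$, the terms with $c_0+\lambda$ cancel up to $o(1)\nu$. We are left with
\[
\sum_i\Theta_i(x_i)\ge\frac{\pi S^2}L+\pi\nu^2\log\frac\nu{\ell'^2}-C''\nu(1+\sqrt\nu),
\]
where $C''$ is absolute. Together with Lemma \ref{lem:dyson}, this completes the proof.
\qed

\section{Binding Energy and Droplet Profiles}

Taking $Y=0$ and $M=1$ in Proposition \ref{prop:box}, and using \eqref{shift}, we obtain
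\begin{equation}\label{stab}
H\ge-\Big(\frac\pi\ee+\frac CK\Big)\frac NL\qquad\text{for all }N,\text{ if }L\ge L_0(K).
\end{equation}
We now turn to the upper bound.

\begin{lem}\label{lem:upper}
Under the assumptions of Theorem \ref{thm2}, we have $\limsup E(N)/L\le e(m)$.
\end{lem}

\noindent{\bf Proof.}
By density it is enough to obtain the bound $\cE(u)$, for a given $0\le u\in C_c^\infty$ with $\int u^2=m$.

\vskip 0.1truein
\noindent{\bf Step 1.} \emph{Short-range correlations.}
Let $f_{\sigma,\tau}$ be the scattering solution in $B_r$, normalized to be $1$ on $\partial B_r$ and extended by $1$. Put
\[
J=\min_{\sigma_i=\sigma_j}f_{\sigma_i,\sigma_j}(x_i-x_j)\cdot\max_{\sigma_i\ne\sigma_j}f_{+,-}(x_i-x_j),
\]
where $i<j$, and an empty minimum or maximum is $1$. Then $0\le J\le3$. Call a pair \emph{close} if its distance is less than $r$.

Let $\Gamma$ be a state on the two-species Fock space whose particles lie in a disc of radius $C\sqrt L$ about the origin. Suppose that
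\begin{enumerate}
\item[(a)] its $k$-particle densities satisfy $\rho^{(k)}\le CL^k$ for $k\le4$;
\item[(b)] $|\rho^{(2)}_{\sigma,\tau}(x,y)-\rho^{(2)}_{\sigma,\tau}(x,x)|\le L^3r$ for $|x-y|<r$;
\item[(c)] the kinetic energy on the set where some pair is close is at most $L^{10}r^2$.
\end{enumerate}
We claim that $\operatorname{tr}J\Gamma J=1+O(L^{-10})$, and that the energy of $J\Gamma J$ is at most
\begin{equation}\label{jastrow}
\Big\langle\sum_i(-\Delta_i+U_{\sigma_i})\Big\rangle_\Gamma+\sum_{\sigma,\tau}g_{\sigma,\tau}(r)\int\rho^{(2)}_{\sigma,\tau}(x,x)\,dx+O(L^{-10}).
\end{equation}

Indeed, $J=1$ if no pair is close, and $\langle|\nabla J|^2\rangle_\Gamma\le CL^3$. By (a), (c) and the Cauchy-Schwarz inequality, we may drop the cross term with $\nabla J$, and replace $J^2$ by $1$ in the trace and in the one-body energy. There remains the expectation of $|\nabla J|^2+J^2\sum_{i<j}v$. If at most one pair is close, this function equals $\sum_{i<j}(2|\nabla f|^2+vf^2)(x_i-x_j)$. In general, both functions are bounded in size by $C\sum_{i<j}(|\nabla f|^2+|v|f^2)(x_i-x_j)$. Since $\int(|\nabla f|^2+|v|f^2)\le C$, property (a) shows that configurations with two close pairs contribute $O(L^6r^2)$. Finally, $\int(2|\nabla f|^2+vf^2)=2g_{\sigma,\tau}(r)$, so (b) gives \eqref{jastrow}.

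\vskip 0.1truein
\noindent{\bf Step 2.} \emph{Pairing in the relative mode.}
Let
\[
\varrho(x)=(1-L^{-1/4})\frac N{mL}\,u\Big(\frac x{\sqrt L}\Big)^2,\qquad b(x)=g\varrho(x).
\]
For $b$ in a bounded subset of $[0,\infty)$, define Fourier multipliers by
\[
\alpha^0_b=-\frac b{\sqrt{p^4+4bp^2}},\qquad\hat\alpha_b=\alpha_b^0\,J_0(r|p|),\qquad\hat\gamma_b=\sqrt{\tfrac14+\hat\alpha_b^2}-\tfrac12 .
\]
The function $(1+|p|)\big(\alpha^0_b+b/(p^2+1)\big)$ is uniformly integrable. The circular mean of the Green function of $1-\Delta$ equals $K_0(r)I_0(|x|)/2\pi$ inside $B_r$ and $I_0(r)K_0(|x|)/2\pi$ outside. Thus the kernel $\alpha_b(x)$ and the multiplier $\hat\gamma_b$ satisfy
\begin{equation}\label{kernels}
|\alpha_b|\le C\lambda,\qquad|\nabla\alpha_b(x)|\le C+\frac{C\,1_{\{|x|>r\}}}{|x|},\qquad\int\hat\gamma_b\le C,\qquad\int p^2\hat\gamma_b\le C\lambda .
\end{equation}
Let $\gamma^0_b$ be $\hat\gamma_b$ with $J_0$ replaced by $1$. A direct computation gives $(p^2+2b)\gamma_b^0+2b\alpha_b^0=-b\,t_b$. We have $|\hat\gamma_b-J_0^2\gamma_b^0|\le C\min\{|p|^{-1},|p|^{-8}\}$, and
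\[
\int\frac{J_0(r|p|)-J_0(r|p|)^2}{p^2+1}\,dp=2\pi K_0(r)\big(1-I_0(r)\big)\to0 .
\]
Dominated convergence now yields, uniformly in $b$,
\begin{equation}\label{local}
\int\big[(p^2+2b)\hat\gamma_b+2b\hat\alpha_b\big]\frac{dp}{4\pi^2}=-b\int t_b(p)J_0(r|p|)^2\frac{dp}{4\pi^2}+o(1).
\end{equation}

Take a real $\chi\in C_c^\infty$ with $\|\chi\|_2=1$, let $\chi_y(x)=L^{-1/4}\chi(L^{-1/4}(x-y))$, and define the operators
\[
\gamma=\int\chi_y\,\gamma_{b(y)}\,\chi_y\,dy,\qquad\alpha=\int\chi_y\,\alpha_{b(y)}\,\chi_y\,dy .
\]
They have real symmetric kernels, $\operatorname{tr}\gamma\le CL$, and $\big(\begin{smallmatrix}\gamma&\alpha\\\alpha&1+\gamma\end{smallmatrix}\big)\ge0$. Any such pair consists of the one-body and pairing matrices of a centered quasi-free state, see \cite[Appendix A]{LNSS}.

Write the field operators as $a_\pm=(a_{\rm t}\pm a_{\rm r})/\sqrt2$. Let $\Gamma$ be coherent with amplitude $\sqrt\varrho$ in the mode $a_{\rm t}$, and equal to this quasi-free state in the mode $a_{\rm r}$. Properties (a)--(c) follow from Wick's theorem and \eqref{kernels}. For (c), note that $\nabla\alpha$ occurs at most twice in each term, is $O(\lambda)$ on close pairs, and has local $L^2$ norm $O(\lambda)$.

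Each species has density $\frac12(\varrho(x)+\gamma(x,x))$. With all kernels evaluated at $(x,x)$, Wick's theorem gives
\[
4\rho^{(2)}_{\sigma,\tau}=\varrho^2+2\sigma\tau\varrho\alpha+(\sigma+\tau)^2\varrho\gamma+\alpha^2+2\gamma^2 .
\]
By \eqref{running},
\[
\sum_{\sigma,\tau}g_{\sigma,\tau}(r)\rho^{(2)}_{\sigma,\tau}=2b(\alpha+\gamma)+\frac{b^2}{2\pi}(c_0+\lambda)+O(\lambda^2/L).
\]
All these functions vanish outside a set of area $O(L)$. The cutoffs $\chi_y$ add $O(L^{1/2})$ to the kinetic energy, and $|b(x)-b(y)|\le CL^{-1/4}$ on the support of $\chi_y$. By \eqref{local} and Lemma \ref{lem:int}, the expression \eqref{jastrow} is therefore
\begin{equation}\label{gc}
\int\Big(|\nabla\sqrt\varrho|^2+\frac{U_++U_-}2\varrho+F\Big(\frac b{2\pi}\Big)\Big)dx+o(L)=L\,\cE(u)+o(L).
\end{equation}

\vskip 0.1truein
\noindent{\bf Step 3.} \emph{Fixing the particle number.}
In $\Gamma$ the total particle number has mean $N(1-L^{-1/4})+O(L)$ and variance $O(L^2)$. By Chebyshev's inequality and $J\le3$, the sectors of $J\Gamma J$ with particle number outside $[N-2NL^{-1/4},N]$ have weight $o(1)$ and contribute $o(L^2)$ to the mean number. By \eqref{stab}, they contribute at least $-o(L)$ to the energy. Thus some sector inside this interval contains a normalized state of energy at most $L\cE(u)+o(L)$.

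We add the missing $n\le CL^{7/4}$ particles, with $|\sum\sigma_i|\le1$, in a disc of radius $\sqrt L$ at distance $\sqrt L$ from the first. Their state is $J$ times a product of one smooth orbital of width $\sqrt L$. By Step 1 and \eqref{running}, their energy is at most $Cn/L+CL^{-1}(g+\lambda n^2L^{-2})+o(1)=o(L)$. This proves the lemma.
\qed

\vskip 0.1truein
\noindent{\bf Proof of Theorem \ref{thm1}.}
Placing two systems far apart shows that $E(N)$ is subadditive. Hence $\lim E(N)/N=\inf E(N)/N$, and this number is finite by \eqref{stab}. Taking $u^2=1/\ee$ on a large disc gives $e(m)/m\to-\pi/\ee$ as $m\to\infty$. We apply \eqref{stab} with $K$ large, and Lemma \ref{lem:upper} with $N=\lfloor mL^2\rfloor$ and $m$ large. It follows that
\[
L\,\inf_N\frac{E(N)}N\to-\frac\pi\ee\quad\text{as }\eps\to0 .
\]
Restoring the unit $\xi^{-2}$ gives \eqref{binding}.
\qed

\subsection{Proof of Theorems \ref{thm2} and \ref{thm3}}

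Let $\Psi\ge0$ be normalized with $\langle\Psi,H\Psi\rangle\le CL$. Put $V^M_\pm=\min\{V_\pm,M\}$ and $V^M=\frac12(V^M_++V^M_-)$, and define
\[
\cE_M(u)=\int_{\R^2}\big(|\nabla u|^2+V^Mu^2+F_M(u^2)\big).
\]
In Steps 1--3 the numbers $M,K,\Lambda$ are fixed and $L\to\infty$. The letter $Q$ denotes squares of side $K$, with $n_Q$ particles and label sum $S_Q$.

\vskip 0.1truein
\noindent{\bf Step 1.} \emph{Localization of the occupation numbers.}
Let $0\le\theta_Q\le1$ be supported in $Q$, equal to $1$ outside a boundary layer of width $L^{-1/8}$, and satisfy $|\nabla\theta_Q|\le L^{1/8}$. Put $\tilde n_Q=\sum_i\theta_Q(x_i)$. Let $\eta(t)=\cos(\pi t/2)1_{\{|t|\le1\}}$, so that $\sum_{k\in\mathbb Z}\eta(t-k)^2=1$. For each finitely supported family of integers $\mathbf k=(k_Q)$, set
\[
\Psi_{\mathbf k}=\Psi\prod_Q\eta\big(L^{-3/4}\tilde n_Q-k_Q\big).
\]
Then $\sum\Psi_{\mathbf k}^2=\Psi^2$, and the IMS error is at most $CNL^{-5/4}=o(L)$.

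Choose $z$ uniformly and then $\mathbf k$ with probability $\|\Psi_{\mathbf k}\|_2^2$. Put $\Phi=\Psi_{\mathbf k}/\|\Psi_{\mathbf k}\|_2$, and choose $X$ with density $\Phi^2$. The resulting $X$ has density $\Psi^2$ and is independent of $z$. By \eqref{shift},
\begin{equation}\label{measure}
\langle\Psi,H\Psi\rangle\ge\E\langle\Phi,H^z\Phi\rangle-o(L),\qquad\E\sum_Q(n_Q-\tilde n_Q)\le CL^{-1/8}N .
\end{equation}

We now use the variable $y=x/\sqrt L$. Let $\rho_\Phi(y)$ be the density of the conditional mean of $\mu_++\mu_-$, given $z$ and $\mathbf k$. Let $\rho_X(y)$ be equal to $n_Q/(LK^2)$ on $Q/\sqrt L$. Both functions have integral $N/L^2$.

\vskip 0.1truein
\noindent{\bf Step 2.} \emph{The gradient term.}
Define
\[
I_\Lambda(\rho)=\sup_{|\mathsf Y|\le\Lambda}\int\big(\mathsf Y\cdot\nabla\rho-\rho|\mathsf Y|^2\big)dy .
\]
For $Y(x)=L^{-1/2}\mathsf Y(y)$ we have the identity
\[
\sum_i\|\nabla_i\Phi\|_2^2=\sum_i\|\nabla_i\Phi-Y(x_i)\Phi\|_2^2+L\int\big(\mathsf Y\cdot\nabla\rho_\Phi-\rho_\Phi|\mathsf Y|^2\big)dy .
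\]
We apply Proposition \ref{prop:box} to the first term on the right together with the interaction, and then take the supremum over $\mathsf Y$.

For the traps we use $V_\sigma\ge V^M+\frac\sigma2(V^M_+-V^M_-)$. The difference $V_+^M-V_-^M$ is continuous and bounded by $M$, and its compact support meets $O(L)$ squares. Its contribution to the energy is thus at least $-\frac M{2L}\sum_Q(|S_Q|-L^{3/4})_+-o(L)$. With
\[
\Pi=\frac1{2L^2}\sum_Q\big(|S_Q|-L^{3/4}\big)_+,
\]
we conclude that
\begin{equation}\label{lower1}
\frac{\langle\Psi,H\Psi\rangle}L\ge\E\Big[I_\Lambda(\rho_\Phi)+\int V^M\rho_\Phi+\int F_M(\rho_X)+\Pi\Big]-\frac{C_M}K-o(1).
\end{equation}
Here and below $C_M$ may depend on $m$ and on the assumed energy bound. In particular,
\begin{equation}\label{BV}
\E\|\nabla\rho_\Phi\|_1\le\E I_\Lambda(\rho_\Phi)+N/L^2\le C_M .
\end{equation}

Define the random function $u>0$ by $u^2=\rho_\Phi*\frac{2\Lambda^2}\pi\ee^{-2\Lambda|\cdot|}$. Then $|\nabla u|\le\Lambda u$. Since $I_\Lambda$ is convex and translation invariant, we get
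\begin{equation}\label{smooth}
\|\nabla u\|_2^2=I_\Lambda(u^2)\le I_\Lambda(\rho_\Phi),\qquad\|u^2-\rho_\Phi\|_1\le\Lambda^{-1}\|\nabla\rho_\Phi\|_1 .
\end{equation}

\vskip 0.1truein
\noindent{\bf Step 3.} \emph{Comparison of the densities.}
The conditional mean of $\rho_X$ is the average of $\rho_\Phi$ over squares of side $K/\sqrt L$. It differs from $\rho_\Phi$ by at most $CKL^{-1/2}\|\nabla\rho_\Phi\|_1$ in $L^1$. Moreover, each $\tilde n_Q$ varies by at most $2L^{3/4}$ on the support of $\Phi$. By \eqref{measure}, \eqref{BV} and \eqref{smooth}, we can therefore write
\begin{equation}\label{compare}
\rho_X-u^2=R_1+R_\infty,\qquad\E\|R_1\|_1\le\frac{C_M}\Lambda+o(1),\qquad\|R_\infty\|_\infty\le2L^{-1/4}.
\end{equation}
The function $F_M$ is Lipschitz, and $F_M(\rho)=o(\rho)$ at $0$. Up to an arbitrarily small multiple of $\rho$, it is a Lipschitz function vanishing near $0$. For such a function, $R_\infty$ matters only on a set of bounded area. Hence \eqref{lower1} gives
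\begin{equation}\label{lower2}
\frac{\langle\Psi,H\Psi\rangle}L\ge\E\big[\cE_M(u)+\Pi\big]-C_M\Big(\frac1K+\frac1\Lambda\Big)-o(1).
\end{equation}

\vskip 0.1truein
\noindent{\bf Step 4.} \emph{Conclusion.}
By a diagonal argument, we let $M,K,\Lambda\to\infty$ with $L$ in such a way that all errors in \eqref{compare} and \eqref{lower2} tend to zero. Lemma \ref{lem:compact} gives $\cE_M(u)\ge e(m)-o(1)$, uniformly in $u$. Together with Lemma \ref{lem:upper}, this proves Theorem \ref{thm2}.

Now let $\Psi$ be as in Theorem \ref{thm3}. Then \eqref{lower2} shows that $\cE_M(u)\to e(m)$ and $\Pi\to0$ in probability. By Lemma \ref{lem:compact}, the $L^2$ distance from $u$ to $\mathcal G_m$ tends to zero in probability. The set $\mathcal G_m$ is compact up to translations, and $\int\rho_X=\int u^2$. So \eqref{compare} improves to $\|\rho_X-u^2\|_1\to0$ in probability. It follows that
\[
\frac1{L^2}\sum_Q|S_Q|\le2\Pi+\int\min\{\rho_X,L^{-1/4}\}\to0
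\]
in probability. We may assume $K/\sqrt L\to0$, and then $d(\mu_\pm,\frac12\rho_X)\to0$ in probability as well. This proves \eqref{profile}.
\qed

\appendix
\section{Appendix}

\subsection{Scattering solutions and a Bogoliubov integral}

Let $v=v_{\sigma,\tau}$ and $R<s\le1$, and let $f$ be the scattering solution normalized by $f=1$ on $\partial B_s$. We used the fact that, for radial $\psi\in H^1(B_s)$,
\begin{equation}\label{dyson}
\int_{B_s}\Big(|\nabla\psi|^2+\frac12v\psi^2\Big)\ge g_{\sigma,\tau}(s)\,\psi(s)^2,\qquad\text{with equality for }\psi=f .
\end{equation}
For $v\ge0$ this is the variational characterization of the scattering length, and $0\le f\le1$; see \cite[Appendix A]{LY}.

For the attraction, we return briefly to the original units. For small $\eps$, the equation $f=1-\frac\eps{4\pi}\log|\cdot|*(Wf)$ is solved on $B_1$ by a Neumann series, and $f=1+O(\eps)$ there. Outside $B_1$ we have $f=1-\frac\eps{4\pi}\big(\int Wf\big)\log|x|$. Consequently
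\[
\log\sca_{+,-}=\frac{4\pi}\eps+\iint W(x)W(y)\log|x-y|\,dx\,dy+O(\eps).
\]
As $f>0$ for $|x|<\sca_{+,-}$, the substitution $\psi=f\phi$ proves \eqref{dyson}. These formulas give $\eps=(2\pi+o(1))/L$, and $1\le f_{+,-}\le2+o(1)$ for the function used in Section 4. They also show that multiplying $\eps$ by $1+O(L^{-2})$ changes $\log\sca_{+,-}$ by $O(L^{-1})$, and hence $g_{+,-}(s)$ by $O(L^{-3})$.

\begin{lem}\label{lem:int}
Uniformly for bounded $b>0$, the function \eqref{tb} satisfies
\[
\int_{\R^2}t_b(p)J_0(r|p|)^2\frac{dp}{4\pi^2}=\frac b{4\pi}\Big(2\lambda+2c_0-\log\frac b{2\pi}+O(r)\Big).
\]
\end{lem}

\noindent{\bf Proof.}
Take $t=t_b(p)$ as the variable, so that $p^2=b(1-t)^2/t$. As $P\to\infty$,
\[
\int_{|p|<P}t_b\,\frac{dp}{4\pi^2}=\frac b{4\pi}\int_{t_b(P)}^1\Big(\frac1t-t\Big)dt=\frac b{4\pi}\Big(\log\frac{P^2}b-\frac12+o(1)\Big).
\]
Thus $t_b-b/(p^2+b)$ has integral $-b/8\pi$ with respect to $dp/4\pi^2$. This difference is bounded by $C\min\{1,b^2p^{-4}\}$, so inserting $J_0(r|p|)^2$ changes its integral by $O(rb)$. Finally,
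\[
\int\frac{J_0(r|p|)^2}{p^2+b}\frac{dp}{4\pi^2}=\frac{I_0(r\sqrt b)K_0(r\sqrt b)}{2\pi}=\frac1{4\pi}\Big(\log\frac4{br^2}-2\gamma_E+O(r)\Big).
\]
The lemma follows from $2c_0=\log\frac2\pi-2\gamma_E-\frac12$.
\qed

\subsection{The limiting problem \eqref{funct}}

\begin{lem}\label{lem:compact}
Let $M_k\to\infty$, $0\le u_k\in H^1$ and $\int u_k^2\to m>0$. Then $\liminf\cE_{M_k}(u_k)\ge e(m)$. If $\cE_{M_k}(u_k)\to e(m)$, a subsequence converges in $L^2$ to an element of $\mathcal G_m$, after translations if $V_\pm\equiv0$. In particular, $\mathcal G_m$ is nonempty and compact in $L^2$ up to translations.
\end{lem}

\noindent{\bf Proof.}
We may assume that $\cE_{M_k}(u_k)$ is bounded. Since $F_M(\rho)\ge-\pi\rho/\ee$, the sequence $u_k$ is bounded in $H^1$ and hence in $L^6$. It follows that $\int(F-F_{M_k})(u_k^2)\to0$. In the trapped case, the bound on $\int V^{M_k}u_k^2$ gives compactness in $L^q$ for $2\le q<\infty$, and we conclude by lower semicontinuity.

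If $V_\pm\equiv0$, then $\cE_{M_k}(u_k)=\cE(u_k)+o(1)$. After normalizing the mass, we only need compactness of minimizing sequences of $e(m)$ up to translations. By the concentration-compactness principle \cite{Lions}, this holds if $e(m)<0$, which excludes vanishing, and if $e(m)<e(m')+e(m-m')$ for $0<m'<m$, which excludes dichotomy.

The first condition follows from $\cE(tu(t\,\cdot))=t^2\big(\cE(u)+\pi\log t^2\int u^4\big)$ with $t$ small. Since $F(\rho)\ge-C\rho^{3/2}$, it implies that $\|\nabla u\|_2$ stays away from zero along minimizing sequences. The identity
\[
\cE\big(u(\cdot/\sqrt s)\big)=s\,\cE(u)-(s-1)\|\nabla u\|_2^2
\]
then gives $e(sm)<s\,e(m)$ for all $s>1$ and $m>0$, and this implies the second condition. The last assertion of the lemma follows from the others because $\cE_M\le\cE$.
\qed

\subsection{Proof of Lemma \ref{lem:small}}

Let $Q$ have side $\ell=\ell_*$, so that $\log(\ell/R)\le C\log L$. Let $H^+$ be the form \eqref{HQ} without drift and without attraction. Let $d_i$ be the maximum of $R$ and the distance from $x_i$ to the nearest other particle of the same species. If there is no such particle, put $d_i=2\ell$. Write $\mathcal D=\sum_id_i^{-2}$.

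We first show that
\begin{equation}\label{hardy}
\mathcal D\le C\log^2L\;H^+ .
\end{equation}
Fix $X_i$ and divide $Q$ into the Voronoi cells of the other particles of species $\sigma_i$. These cells are convex. Along a ray from the center of a cell to its boundary, let $\mathsf e=\int(\psi'^2+\frac12v_{\sigma_i,\sigma_i}\psi^2)s\,ds$. By \eqref{v:scaled} we have $\int_{s<cR}R^{-2}\psi^2s\,ds\le C\mathsf e$. Comparison with the values on $[cR/2,cR]$ gives $\psi(s)^2\le C\mathsf e\log L$ for $s\ge cR$. Thus
\[
\int\frac{\psi^2}{\max\{R,s\}^2}\,s\,ds\le C\mathsf e\log^2L .
\]
Integrating and summing over $i$ gives \eqref{hardy}. If a particle is alone in its species, its term in $\mathcal D$ is smaller than any other term, so it does not matter.

Let $\mathcal W$ be the number of pairs of different species at distance at most $R$. We next show that
\begin{equation}\label{count}
R^{-2}\mathcal W\le C\log L\,(H^++\mathcal D).
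\end{equation}
Let $i$ run over the species $+$ and $j$ over the species $-$. For $d_j\ge4R$, the convex sets $D_j=Q\cap B_{d_j/2}(x_j)$ are disjoint, and each contains a disc of radius $cd_j$. Hence
\[
R^{-2}\int_{Q\cap B_R(x_j)}\psi^2\le C\log L\int_{D_j}\big(|\nabla\psi|^2+d_j^{-2}\psi^2\big).
\]
If $D_j$ contains two or more of the points $x_i$, each of them has $d_i\le d_j$. Therefore
\[
d_j^{-2}\,\#\{i:x_i\in D_j\}\le d_j^{-2}+\sum_{x_i\in D_j}d_i^{-2},
\]
which accounts for the pairs with $d_j\ge4R$.

For the remaining pairs, tile the plane by cells of diameter $cR$. Let $\mathsf a_c$ count the points $x_i$ in the cell $c$, and let $\mathsf b_c$ count the points $x_j$ in it with $d_j<4R$. Using $\mathsf a_c\le1+(\mathsf a_c-1)_+$, the number of these pairs is at most
\[
C\sum_c\big[\mathsf b_c+\mathsf b_c(\mathsf b_c-1)+\mathsf a_c(\mathsf a_c-1)\big]\le CR^2(\mathcal D+H^+),
\]
by \eqref{v:scaled}. This proves \eqref{count}.

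By \eqref{v:scaled}, \eqref{hardy} and \eqref{count}, the attraction is at most $CL^{-1}\log^3L\;H^+$. Removing the drift costs half of the kinetic energy plus $n\le4\ell^2\mathcal D$, and $\ell$ is exponentially small. Thus $H_Q\ge c\,\mathcal D/\log^2L$. Finally, if a square $D$ of side at least $R$ holds $n_D\ge3$ particles, then its majority species gives $\mathcal D\ge n_D/(4|D|)$. Hence $\nu/|Q|+\cC_Q\le C\mathcal D/L$, and the lemma follows.
\qed

\end{document}
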